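# Heavy Tail Robust Growth Rates for Last Passage Percolation on Log-Correlated Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of the last passage time across a box of side $n$ in two basic logarithmically correlated environments. For the Gaussian branching random walk, Ganguly, Ginsburg and Nam (2024) placed it between $n(\log n)^{1/2}/\log\log n$ and $n\log n$. They asked for the true correction, both there and for the Gaussian free field. We prove that the order is $n(\log n)^{3/4}$ for the branching random walk in every dimension, and for the planar free field. In the plane we also allow arbitrary centered increments. The expected passage time then has this order if and only if the increments have a finite variance, in which case their law affects the leading term only through that variance. To reach this condition we trim each increment by the size of its potential contribution to a path, and correct for the resulting bias.

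*Keywords:* last passage percolation; branching random walk; Gaussian free field; tail trimming; universality

## 1 Introduction

We study the largest total weight $L_n$ that a directed lattice path can collect in a box of side $n$, when the weights have a hierarchical correlation structure. Such an environment is a sum of about $\log n$ layers, one for each dyadic scale. A path can gain order $n$ from any single layer, but it cannot exploit all layers fully at once. The problem is to quantify this conflict.

Ganguly, Ginsburg and Nam (2024) initiated the subject. For the Gaussian branching random walk they proved
$$K^{-1}\,\frac{n(\log n)^{1/2}}{\log\log n}\le E[L_n]\le Kn\log n .$$
They left open the sharp logarithmic factor for this model and for the Gaussian free field. To our knowledge these are the best bounds available.

Our first contribution settles the question: in both models $L_n$ has order $n(\log n)^{3/4}$. Neither of the earlier exponents is sharp.

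Our second contribution identifies the increment laws for which the planar branching random walk behaves as in the Gaussian case. A finite variance is necessary and sufficient. Under it, $L_n$ is asymptotic to the Gaussian mean times the standard deviation. This contrasts with independent weights, where a finite variance does not even guarantee linear growth.

The second result uses an idea from Chaudhuri and Hill (2024), who estimate treatment effects from a heavy tailed product of a weight and an outcome. They trim by the product rather than by either factor, measure dispersion by the trimmed variance, and add back the bias. Our summands are also products: the increment $\xi_B$ of a box $B$ times the number of path vertices in $B$. For a box of side $2^k$ we therefore trim by $Z_B=2^k\xi_B$. A given value of $\xi$ falls in a given dyadic band of $|Z|$ for at most one $k$. Each band thus carries at most one copy of the variance, however many layers there are. This is why two moments suffice. We borrow the idea only, and use none of their theorems.

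Section 2 describes the models and earlier work. Section 3 states the results, and Section 4 concludes. Appendix A builds the approximations of paths, and Appendix B proves the theorems.

Throughout, $n=2^N$ with $N\ge1$. The constant $K\in(0,\infty)$ depends at most on the dimension and may differ between occurrences. The indicator of an event or set is $\mathbf 1$, and $a_+=\max\{a,0\}$.

## 2 Framework and Literature Review

### 2.1 Passage Times in Hierarchical Environments

Let $d\ge2$ and $V=\{0,\dots,n-1\}^d$. Let $\Pi$ be the set of paths from $(0,\dots,0)$ to $(n-1,\dots,n-1)$ in which each step raises one coordinate by one. For a random field $Y$ on $V$, put
$$H(\gamma)=\sum_{v\in\gamma}Y(v),\qquad L_n=\max_{\gamma\in\Pi}H(\gamma).$$
For $0\le k\le N$, let $\mathcal D_k$ be the partition of $V$ into boxes of side $2^k$. Sums over $B$ run over all these boxes unless restricted.

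**Assumption A1 (Branching Random Walk):** $Y=\sum_B\xi_B\mathbf 1_B$, where the $\xi_B$ are iid copies of an integrable $\xi$ with $E[\xi]=0$.

**Assumption A1′ (Gaussian Increments):** A1 holds and $\xi$ is standard normal.

**Assumption A2 (Free Field):** $d=2$, $Y=0$ off $V$, and $Y$ has density proportional to $\exp\{-\frac12\sum_{u\sim v}(Y(u)-Y(v))^2\}$. The sum runs over the edges of $\mathbb Z^2$.

Let $\tau_B(\gamma)$ be the number of vertices of $\gamma$ in $B$. Under A1, $H(\gamma)=\sum_B\xi_B\tau_B(\gamma)$. For $B\in\mathcal D_k$ we have $\tau_B\le d2^k$, hence
$$\sum_{B\in\mathcal D_k}\tau_B(\gamma)^2\le d^2n2^k,\qquad \sum_B\tau_B(\gamma)^2\le Kn^2. \tag{1}$$

### 2.2 Existing Methods

**Independent Weights.** Cox, Gandolfi, Griffin and Kesten (1993) and Martin (2002, 2004) gave conditions for linear growth. Ganguly, Ginsburg and Nam (2024, Theorem 5) showed that a finite variance is not enough in the plane. Baslingker, Spivak and Virág (2026a, b) found the exact condition. These criteria concern independent vertex weights.

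**Hierarchical Weights.** Besides the bounds above, Ganguly, Ginsburg and Nam (2024, Theorem 4) showed that the Gaussian branching random walk has fluctuations of order $n$. For independent weights with an inverse square tail, their lower bound has the exponent $3/4$, up to a $\log\log n$ factor.

**Matching and Random Interfaces.** The exponent $3/4$ appears in the grid matching theorem of Leighton and Shor (1989), in Talagrand's (2021) proof of it through ellipsoids, and in Ding and Wirth (2023). Otto, Palmieri and Wagner (2026) study a related problem for curves in a Brownian potential. Our lower bound adapts the repeated bending of curves used in this literature.

In those problems the variance between two curves is the area between them. The free field obeys such a bound, so Talagrand's method would also give our upper bound in that case. The branching random walk does not, since it jumps across the faces of dyadic boxes. We instead approximate the positions at which a path crosses those faces. The construction draws on adaptive partitions (Birman and Solomjak, 1967), tree codes (Cohen, Dahmen, Daubechies and DeVore, 2001), and square sums of deviations from chords (Jones, 1990).

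**Tail Trimming.** Chaining with a different truncation at each link goes back to Ossiander (1987) and Andersen, Giné, Ossiander and Zinn (1988). We combine it with the trimming criterion described above. Our comparison with Gaussian increments uses interpolation, as in Carmona and Hu (2006), with a separate temperature at each scale.

## 3 Growth of the Passage Time

### 3.1 Gaussian Environments

**Theorem 3.1.** *Let A1′ hold with any $d\ge2$, or let A2 hold.*

*a. For all large $n$,*
$$K^{-1}nN^{3/4}\le E[L_n]\le KnN^{3/4}.$$

*b. For all $t>0$, $P(|L_n-E[L_n]|>tn)\le2e^{-t^2/K}$. In particular $L_n/E[L_n]\to1$ in probability.*

**Remark 1.** Claim (b) is standard Gaussian concentration, and is already in Ganguly, Ginsburg and Nam (2024) for the branching random walk. The new content is (a).

**Remark 2.** The exponent has a short explanation. By changing its slope by $\varphi$, a path can choose between two corridors of about $1/\varphi$ boxes. The better corridor has an average increment of order $\varphi^{1/2}$. Slope changes at different scales are orthogonal, so a directed path can afford $N\varphi^2\approx1$. The gain per unit length is then $N\varphi^{1/2}\approx N^{3/4}$.

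### 3.2 The Tail-Trimmed Bound

For a threshold $c>0$, define the trimmed second moment and a bound on the trimming bias:
$$\sigma^2(c)=E[\xi^2\mathbf 1(|\xi|\le c)],\qquad \mathcal B(c)=E[|\xi|\mathbf 1(|\xi|>c)].$$

**Theorem 3.2.** *Let A1 hold with $d=2$. For every $n$ and $c>0$,*
$$E[L_n]\le K\Big\{cN^{2/3}+\frac{n^2\sigma^2(c)}{c}N^{5/6}+n^2\mathcal B(c)\Big\}. \tag{2}$$
*If $\sigma^2=E[\xi^2]<\infty$, then $E[L_n]\le K\sigma nN^{3/4}$.*

**Remark 3.** The constant does not depend on the law of $\xi$, and the first two terms in (2) have geometric mean $\sigma(c)nN^{3/4}$. If $P(|\xi|>t)\sim t^{-2}$, the choice $c=nN^{7/12}$ gives $E[L_n]=O(nN^{5/4})$. We do not prove a matching lower bound for that case.

### 3.3 Large Sample Properties

Let $\mu_n$ denote $E[L_n]$ under A1′ with $d=2$. By Theorem 3.1, it has order $nN^{3/4}$.

**Theorem 3.3.** *Let A1 hold.*

*a. If $d=2$ and $0<\sigma^2=E[\xi^2]<\infty$, then $L_n/(\sigma\mu_n)\to1$ in $L^1$.*

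*b. If $d\ge2$ and $E[\xi^2]=\infty$, then $E[L_n]/(nN^{3/4})\to\infty$.*

**Remark 4.** Symmetry is not required. Claim (b) holds even if only the negative tail is heavy.

## 4 Conclusion

The last passage time on the Gaussian branching random walk and on the planar free field has order $n(\log n)^{3/4}$. For the planar branching random walk, trimming by each box's potential contribution extends the Gaussian leading term to exactly the nondegenerate laws with a finite variance. We have not shown that $\mu_n/(nN^{3/4})$ converges. The exact order under an infinite variance, and the sharp moment condition for $d\ge3$, also remain open.

## A Appendix: Expansions

We use four standard inequalities (Boucheron, Lugosi and Massart, 2013).

- *Bernstein.* Independent centered variables bounded by $M$, with total variance at most $v$, have a sum exceeding $\sqrt{2vt}+Mt$ with probability at most $e^{-t}$.
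- *Hoeffding.* If the $\xi_B$ are independent, centered and bounded by $b$, then $P(\sum a_B\xi_B>b\|a\|_2\sqrt{2t})\le e^{-t}$. For standard normals this holds with $b=1$.
- *Gaussian concentration.* The maximum of finitely many centered jointly Gaussian variables, with variances at most $v$, deviates from its mean by more than $t$ with probability at most $2e^{-t^2/(2v)}$.
- *Efron–Stein.* $\operatorname{Var}F\le\sum_BE[(F-F^{(B)})_+^2]$, where $F^{(B)}$ is $F$ with the independent input $\xi_B$ resampled.

Let $\mathcal F$ be the set of nondecreasing integer functions on $\{0,\dots,n\}$ with $f(0)=0$ and $f(n)=n-1$. Fix $f\in\mathcal F$. For a dyadic interval $I\subset[0,n]$ of length $|I|\ge1$, define:

- $\Delta_I$, the increment of $f$ over $I$;
- $R_I\le\Delta_I$, the largest absolute difference, at integer points, between $f$ and its chord over $I$;
- $\omega_I$, the signed difference at the midpoint, with $\omega_I=0$ if $|I|=1$;
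- $A_I=(R_I^2|I|)^{1/3}$.

Note that $A_I\le n$.

**Lemma A.1.** *For every $f\in\mathcal F$, $\sum_IA_I\le KnN^{2/3}$.*

**Proof.** Put $\Psi_I=\Delta_I^{2/3}|I|^{1/3}$, $\theta_I=2|\omega_I|/\Delta_I$ and $\rho_I=R_I/\Delta_I$, with $0/0=0$. The halves $I',I''$ of $I$ have increments $\Delta_I(1\pm\theta_I)/2$. By the binomial series,
$$\Psi_{I'}+\Psi_{I''}=\tfrac12\{(1+\theta_I)^{2/3}+(1-\theta_I)^{2/3}\}\Psi_I\le(1-\theta_I^2/9)\Psi_I .$$
Since $\Psi_{[0,n]}\le n$, the $\Psi_I$ of any one generation sum to at most $n$. Telescoping gives $\sum_I\Psi_I\theta_I^2\le9n$.

We next show that
$$\Psi_I\rho_I^2\le100\,\Psi_I\theta_I^2+\tfrac67\big(\Psi_{I'}\rho_{I'}^2+\Psi_{I''}\rho_{I''}^2\big). \tag{A.1}$$
If $\theta_I\ge1/10$, this follows from $\rho_I\le1$. Otherwise let $\rho=\max\{\rho_{I'},\rho_{I''}\}$. From $R_I\le|\omega_I|+\max\{R_{I'},R_{I''}\}$ we get $\rho_I\le\theta_I/2+0.55\rho$, hence $\rho_I^2\le1.25\theta_I^2+0.38\rho^2$. Both halves have $\Psi\ge0.45\Psi_I$, and $0.38/0.45<6/7$. This proves (A.1).

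Summing (A.1) yields $\sum_I\Psi_I\rho_I^2\le Kn$. Finally $A_I=\Psi_I\rho_I^{2/3}$, which vanishes for $|I|=1$. Hölder's inequality gives $\sum_IA_I\le(nN)^{2/3}(Kn)^{1/3}$. QED.

For $C\subset\Pi$, write $\operatorname{osc}_B(C)=\max_{\gamma,\gamma'\in C}|\tau_B(\gamma)-\tau_B(\gamma')|$. A quantity attached to a cell of a partition is also regarded as a function of the paths in that cell.

**Lemma A.2.** *There are partitions $\mathcal P_0,\dots,\mathcal P_N$ of $\Pi$, each refining the next, with $\mathcal P_0$ made of singletons and $\mathcal P_N=\{\Pi\}$. There are also numbers $\kappa_m(C)\ge1$, $C\in\mathcal P_m$, with $\kappa_m(\gamma)$ nonincreasing in $m$, such that the following hold with $x_m=2^m\kappa_m/n$.*

*a. $\sum_m\sum_{C\in\mathcal P_m}e^{-\kappa_m(C)}\le1$, and every path satisfies*
$$\sum_mx_m\le KN^{2/3},\qquad\sum_mx_m^{3/4}\le KN^{3/4},\qquad\sum_mx_m^{1/2}\le KN^{5/6}.$$

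*b. If $\gamma,\gamma'\in C\in\mathcal P_m$, then*
$$\sum_{B\in\mathcal D_k}(\tau_B(\gamma)-\tau_B(\gamma'))^2\le Kn\min\{2^k,\,4^m2^{-k}x_m\}.$$
*Consequently the sum over all $B$ is at most $Kn2^mx_m^{1/2}$.*

*c. If $d=2$ and $C\in\mathcal P_m$, then $\sum_{B\in\mathcal D_k}\operatorname{osc}_B(C)\le Kn2^{m-k}x_m^{1/2}$.*

*d. Under A2, if $\gamma,\gamma'\in C\in\mathcal P_m$, then $\operatorname{Var}(H(\gamma)-H(\gamma'))\le Kn2^mx_m^{1/2}$.*

**Proof.**

**Step 1 (codes for monotone functions).** Fix $1\le m\le N$ and put $\epsilon_I=(8^m/|I|)^{1/2}$. Thus $A_I>2^m$ exactly when $R_I>\epsilon_I$. Let $\mathcal T$ be the tree of intervals $I$ such that $A_J>2^m$ for every dyadic $J\supseteq I$.

The level $m$ code of $f$ consists of $\mathcal T$ and the integers $z_I=\lfloor\omega_I/\epsilon_I\rfloor$, $I\in\mathcal T$. Its length is
$$\lambda_m=3(1+|\mathcal T|)+2\sum_{I\in\mathcal T}\log(1+|z_I|).$$
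There are at most $4^t$ trees with $t$ nodes, and $\sum_{z\in\mathbb Z}(1+|z|)^{-2}<2.3$. The sum of $e^{-\lambda_m}$ over codes is therefore at most $1/4$.

The level $0$ code is $f$ itself, with $\lambda_0=3n$. The same bound holds, because $|\mathcal F|\le4^n$.

A level $m$ cell of $\mathcal F$ is a class of functions having the same codes at levels $m,\dots,N$. Give it the weight $\kappa_m=\sum_{j\ge m}\lambda_j$. The sum of $e^{-\kappa_m}$ over level $m$ cells is at most $4^{-(N-m+1)}$. At level $N$ the tree is empty, so there is one cell.

For $m\ge1$, the bound $|z_I|\le1+(A_I/2^m)^{3/2}$ gives
$$\lambda_m\le3+K\sum_{I:A_I>2^m}\{1+\log(A_I/2^m)\}.$$
Multiply by $2^m$, sum over $m$, and apply Lemma A.1:
$$\sum_m2^m\kappa_m\le2\sum_m2^m\lambda_m\le Kn+K\sum_IA_I\le KnN^{2/3}. \tag{A.2}$$

**Step 2 (width of a cell).** For a level $m$ cell, let $D(r)$ be the difference between the largest and smallest values of $f(r)$ in the cell. We claim that
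$$\sum_{r\in2^k\mathbb Z\cap[0,n]}D(r)^2\le K8^m2^{-k}\kappa_m. \tag{A.3}$$
This is trivial for $m=0$. For $m\ge1$, call the maximal dyadic intervals outside $\mathcal T$ leaves. There are $|\mathcal T|+1$ of them, and each leaf $P$ has $R_P\le\epsilon_P$ throughout the cell.

Let $\Lambda_I$ be the hat function of height one on $I$. Then $f$ is the sum of its chord over $[0,n]$, the expansion $\sum_{I\in\mathcal T}\omega_I\Lambda_I$, and a residual. The residual vanishes at the endpoints of each leaf $P$ and is bounded by $\epsilon_P$ inside it.

For $0<r<n$, the nodes and leaves containing $r$ in their interior form a chain. Let $I(r)$ be its smallest member. Each member $I$ contributes at most $2\epsilon_I$ to $D(r)$, so a geometric sum gives $D(r)\le7\epsilon_{I(r)}$.

The interior of $I$ contains at most $|I|2^{-k}$ multiples of $2^k$. Hence the left side of (A.3) is at most $49\cdot8^m2^{-k}(2|\mathcal T|+1)$, which proves the claim.

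**Step 3 (paths).** For each $x\in\{0,\dots,n-2\}$, a path has one step that raises coordinate $i$ from $x$ to $x+1$. Let $v^i(x)$ be the vertex at which this step starts. For $j\ne i$, define
$$f_{ij}(y)=\#\{x:v^i_j(x)<y\}.$$
These functions lie in $\mathcal F$ and determine the path. Let $\mathcal P_m$ group paths according to the level $m$ cells of all the $f_{ij}$, and let $\kappa_m$ be the sum of the weights of those cells.

**Claim (a).** Step 1 gives the first two bounds. Hölder's inequality gives the other two.

**Claim (b).** Let $B\in\mathcal D_k$ have lowest corner $a$. Apart from the common final vertex, $\tau_B=\sum_i\tau_B^i$, where
$$\tau_B^i=\#\Big(\mathbb Z\cap[a_i,a_i+2^k)\cap\bigcap_{j\ne i}[f_{ij}(a_j),f_{ij}(a_j+2^k))\Big).$$
This formula makes sense for any functions in $\mathcal F$. Replace the functions of $\gamma$ by those of $\gamma'$ one at a time.

Let $J(r)$ be the half-open interval between the extreme values of $f_{ij}(r)$ over its cell. It contains $D(r)$ integers. Replacing $f_{ij}$ changes $\tau_B^i$ by at most
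$$\#(U_B\cap J(a_j))+\#(U_B\cap J(a_j+2^k)), \tag{A.4}$$
where $U_B$ is the intersection of the other sets in the formula. For fixed $a_j$, the sets $U_B$ are disjoint. The squares of (A.4) therefore sum to at most $4\sum_{r\in2^k\mathbb Z}D(r)^2$.

Now use (A.3) for the second term in the minimum, and (1) for the first. Summing the minimum over $k$ gives the last assertion.

**Claim (c).** If $d=2$, then $U_B$ does not depend on the path. Thus (A.4) bounds the oscillation of $\tau_B^i$ over the whole cell. Its sum over $B\in\mathcal D_k$ is at most $2\sum_{r\in2^k\mathbb Z}D(r)$. Apply Cauchy–Schwarz and (A.3).

**Claim (d).** The covariance matrix of the edge gradients of $Y$ is an orthogonal projection. A signed sum of gradients over $q$ distinct edges therefore has variance at most $q$. Telescoping down each column gives
$$\sum_xY(v^1(x))=\sum_{y=0}^{n-1}\ \sum_{x=f_{12}(y)}^{n-2}\{Y(x,y)-Y(x,y-1)\}. \tag{A.5}$$
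The edge sets for $\gamma$ and $\gamma'$ differ in at most $\sum_rD(r)\le Kn2^mx_m^{1/2}$ edges, by Cauchy–Schwarz and (A.3) with $k=0$. The steps in direction 2 are treated in the same way. QED.

Fix a path in each cell. Let $\pi_m\gamma$ be the path fixed in the level $m$ cell of $\gamma$, and write $\tau_B^{(m)}=\tau_B(\pi_m\gamma)$. The paths $\pi_m\gamma$ and $\pi_{m+1}\gamma$ are determined by the level $m$ cell. They share a level $m+1$ cell, and $x_{m+1}\le2x_m$. Hence the bounds in (b) and (d) apply to this pair with the index $m$.

**Lemma A.3.** *Suppose that random variables $X_m(C)$ and numbers $\alpha_m(C)>0$, $C\in\mathcal P_m$, satisfy*
$$P(X_m(C)>u\alpha_m(C))\le e^{-u\kappa_m(C)}\quad\text{for all }u\ge1.$$
*Then $E[\max_\gamma\sum_mX_m(\gamma)]\le2\max_\gamma\sum_m\alpha_m(\gamma)$.*

**Proof.** Let $W$ be the maximum of $1$ and all the ratios $X_m(C)/\alpha_m(C)$. By Lemma A.2.a and $\kappa_m\ge1$, we have $P(W>u)\le e^{1-u}$. Hence $E[W]\le2$. QED.

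The last lemma supplies all our lower bounds. Let $e(q)=E[(\xi_1+\dots+\xi_q)_+]$ for iid copies of $\xi$. The ratio $e(q)/q$ is nonincreasing, because sample means form a reverse martingale.

**Lemma A.4.** *Let $Y=\sum_B\xi_B\psi_B$, with nondegenerate $\xi_B$ as in A1. Suppose either that $\psi_B=\mathbf 1_B$, or that $d=2$ and*
$$\psi_B(v)=\mathbf 1_B(v)\sin^2(\pi v_1/2^k)\sin^2(\pi v_2/2^k),\qquad B\in\mathcal D_k. \tag{A.6}$$
*Then there are integers $q_n\to\infty$ such that, for all large $n$,*
$$E[L_n]\ge K^{-1}nN^{3/4}\,e(q_n)/\sqrt{q_n}.$$

**Proof.**

**Step 1 (construction).** Let $M$ be the smallest power of two that is at least $200d\sqrt N$. Put $\varphi=24/M$ and $q_n=6^dM$. For stages $0\le j<\lfloor N/10\rfloor$, put
$$T_j=n16^{-j},\qquad h_j=T_j/M=2^{k_j}.$$
For large $n$, every $k_j$ is at least $N/2$.

To a function $u$ supported on $[0,n]$, associate the curve
$$z(t)=(t/d)(1,\dots,1)+u(t)(1,-1,0,\dots,0),\qquad0\le t\le d(n-1).$$
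Start with $u_0=0$. At stage $j$, divide $[0,n]$ into segments of length $T_j$. The function $u_j$ will be linear on each of them. Call a segment active if $|u_j'|\le1/(4d)$ there.

On an active segment, consider adding the tent that vanishes at the endpoints and has slopes $\varphi$ and $-\varphi$. Its height is $12h_j$. Let $u^+$ and $z^+$ denote the function and curve with the tent added.

The *corridor* of the segment consists of the boxes in $\mathcal D_{k_j}$ that contain $\lfloor x\rfloor$ for some $x$ with $\|x-z^+(t)\|_\infty\le h_j$ and some $t$ in the middle half of the segment. Add the tent if and only if the sum of $\xi_B$ over the corridor is positive. Doing this on all active segments defines $u_{j+1}$. Let $u$ and $z$ be the final function and curve.

**Step 2 (geometry).** By induction, all slopes are at most $1/(2d)$ in absolute value. Each coordinate of $z$ therefore increases at a speed between $1/(2d)$ and $3/(2d)$.

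The derivative of a tent is orthogonal to $u_j'$, so $\int(u_j')^2\le nN\varphi^2$. Since $16d^2N\varphi^2\le1/2$, at least half of the segments are active at every stage. Later stages move the curve little:
$$\|u-u_{j+1}\|_\infty\le12h_j/15\le h_j.$$

Let $\gamma$ be the directed path through the points $\lfloor z(t)\rfloor$, with simultaneous jumps taken in coordinate order. Each vertex of $\gamma$ is within sup-distance one of the curve. Each is occupied by $\lfloor z(t)\rfloor$ for a time of at most $2d$.

Fix an active segment, and write $h=h_j$ and $T=T_j$. Every vertex of its corridor is within sup-distance $2h$ of $z^+(t)$ for some $t$ in the middle half. Thus the corridor has at most $q_n$ boxes. The coordinate sums of its vertices lie in the interior of the segment, so the corridors of one stage are disjoint. We need two further facts.

*(i) If the tent is not added, then $\gamma$ avoids the corridor.* Otherwise $\|z(s)-z^+(t)\|_\infty\le3h$ for some $s$ and some $t$ in the middle half. This gives $|s-t|\le3dh$ and $|u(s)-u^+(t)|\le3h$. Hence
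$$u^+(t)-u_j(t)\le3h+1.5h+h.$$
But the tent is at least $6h$ on the middle half, a contradiction.

*(ii) If the tent is added, then the sum of $\sum_{v\in\gamma}\psi_B(v)$ over the corridor is at least $T/K$.* Indeed, $\lfloor z(t)\rfloor$ lies in the corridor throughout the middle half. This suffices when $\psi_B=\mathbf 1_B$.

In case (A.6), each coordinate comes within $h/50$ of at most $M/2$ multiples of $h$ during the middle half. It spends time at most $4h/25$ that close to each. Removing these times for both coordinates leaves a time of at least $T/4$. During it, the relevant $\psi_B(\lfloor z(t)\rfloor)$ is at least $\sin^4(\pi/100)$.

**Step 3 (expected weight).** A layer $\mathcal D_k$ used at no stage is independent of $\gamma$, and contributes zero to $E[H(\gamma)]$.

For $k=k_j$, condition on all other layers. This fixes the stage $j$ corridors. The path then depends on layer $k$ only through the events that the corridor sums are positive. Condition on these events as well.

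Boxes outside all corridors have conditional mean zero. Corridors with nonpositive sums are avoided, by (i). In a corridor of $q$ boxes with a positive sum $S$, exchangeability gives each box the conditional mean $E[S\mid S>0]/q$.

By (ii), each active segment thus contributes at least $(T_j/K)e(q)/q\ge(T_j/K)e(q_n)/q_n$ in expectation. Summing over active segments and stages,
$$E[L_n]\ge K^{-1}nN\,e(q_n)/q_n.$$
Since $q_n\le K\sqrt N$, the lemma follows. QED.

## B Appendix: Proofs of Main Results

**Proof of Theorem 3.1.**

**Claim (a), upper bound.** Write
$$H(\gamma)=H(\pi_N\gamma)+\sum_{m<N}\{H(\pi_m\gamma)-H(\pi_{m+1}\gamma)\}.$$
The first term does not depend on $\gamma$ and has mean zero. By Lemma A.2.b or A.2.d, the $m$th difference is a centered Gaussian variable with variance at most $Kn2^mx_m^{1/2}$. Lemma A.3 therefore applies with
$$\alpha_m=K(n2^mx_m^{1/2}\kappa_m)^{1/2}=Knx_m^{3/4}.$$
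By Lemma A.2.a, these sum to at most $KnN^{3/4}$.

**Claim (a), lower bound.** Under A1′, use Lemma A.4 with $e(q)=\sqrt{q/(2\pi)}$.

Under A2, take $\psi_B$ from (A.6), and let $\nabla^2$ be the lattice Laplacian. For real numbers $a_B$, put
$$F_k=\sum_{B\in\mathcal D_k}a_B\psi_B,\qquad F=\sum_kF_k,\qquad s_k^2=\sum_{B\in\mathcal D_k}a_B^2.$$
The second differences of $\psi_B$ are bounded by $K4^{-k}$ and vanish beyond distance one from $B$. Hence $\|\nabla^2F_k\|_2\le K2^{-k}s_k$ and $\|F_k\|_2\le2^ks_k$. Placing the Laplacian on the coarser function in each pair gives
$$\langle F,-\nabla^2F\rangle\le K\sum_{k,l}2^{-|k-l|}s_ks_l\le K\sum_Ba_B^2 .$$

Given a function $w$ on $V$, choose $a_B=\langle\psi_B,w\rangle$. The covariance of $Y$ is the inverse of $-\nabla^2$ with zero boundary values. By Cauchy–Schwarz,
$$\sum_Ba_B^2=\langle F,w\rangle\le\langle F,-\nabla^2F\rangle^{1/2}\operatorname{Var}(\langle Y,w\rangle)^{1/2}.$$
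Thus $\sum_B\langle\psi_B,w\rangle^2\le K\operatorname{Var}\langle Y,w\rangle$ for every $w$.

It follows that $Y$ has the law of $K^{-1/2}\sum_Bg_B\psi_B$ plus an independent centered Gaussian field, where the $g_B$ are iid standard normal. By Jensen's inequality, discarding the second field cannot increase $E[L_n]$. Now apply Lemma A.4.

**Claim (b).** We have $\operatorname{Var}H(\gamma)\le Kn^2$, by (1) under A1′ and by (A.5) under A2. Apply Gaussian concentration. QED.

**Proof of Theorem 3.2.**

**Step 1 (trimming and re-centering).** Put $c_m=c2^{m-N}$, and $Z_B=2^k\xi_B$ for $B\in\mathcal D_k$. Define
$$\xi_{B,m}=\xi_B\mathbf 1(|Z_B|\le c_m),\qquad \eta_{B,m}=\xi_B\mathbf 1(c_{m-1}<|Z_B|\le c_m),\qquad \zeta_B=\xi_B\mathbf 1(|Z_B|>c).$$
A bar denotes subtraction of the mean. Since $E[\xi]=0$,
$$\xi_B=\bar\xi_{B,0}+\sum_{m=1}^N\bar\eta_{B,m}+\bar\zeta_B.$$
Comparing the coefficient of each of these terms verifies the identity
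$$\begin{aligned}H(\gamma)-H(\pi_N\gamma)={}&\sum_{m=0}^{N-1}\sum_B\bar\xi_{B,m}\big(\tau_B^{(m)}-\tau_B^{(m+1)}\big)\\&+\sum_{m=1}^N\sum_B\bar\eta_{B,m}\big(\tau_B^{(0)}-\tau_B^{(m)}\big)+\sum_B\bar\zeta_B\big(\tau_B^{(0)}-\tau_B^{(N)}\big).\end{aligned} \tag{B.1}$$
Again $E[H(\pi_N\gamma)]=0$. We bound the expected maximum of each of the three terms.

**Step 2 (trimmed sums).** The $m$th inner sum of the first term depends only on the level $m$ cell. Its summands are independent, centered and bounded by $4c_m$. By Lemma A.2.b, its variance is at most $K\sigma^2(c)n2^mx_m^{1/2}$.

Since $c_m\kappa_m=cx_m$, Bernstein's inequality allows
$$\alpha_m=K\{\sigma(c)nx_m^{3/4}+cx_m\}$$
in Lemma A.3. The expected maximum is at most $K\{\sigma(c)nN^{3/4}+cN^{2/3}\}$.

**Step 3 (bands and their bias).** On a cell $C\in\mathcal P_m$, the $m$th inner sum of the second term is at most $S+\nu$, where
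$$S=\sum_B|\eta_{B,m}|\operatorname{osc}_B(C),\qquad\nu=E[S].$$
Let $v_k=E[\xi^2\mathbf 1(c_{m-1}<2^k|\xi|\le c_m)]$. These events are disjoint as $k$ varies, so $\sum_kv_k\le\sigma^2(c)$. Also $E|\eta_{B,m}|\le2^kv_k/c_{m-1}$ for $B\in\mathcal D_k$. By Lemma A.2.c,
$$\nu\le K\sum_k\frac{2^kv_k}{c_{m-1}}\,n2^{m-k}x_m^{1/2}\le K\frac{n^2\sigma^2(c)}{c}\,x_m^{1/2}.$$

The summands of $S$ are independent and lie in $[0,2c_m]$. Hence $E[e^{S/(2c_m)}]\le e^{\nu/c_m}$, which gives $P(S>2\nu+2c_mt)\le e^{-t}$.

Apply Lemma A.3 to $S+\nu$ with $\alpha_m=3\nu+2cx_m$. The expected maximum of the second term is at most $K\{n^2\sigma^2(c)N^{5/6}/c+cN^{2/3}\}$.

**Step 4 (largest values).** There are $n^24^{-k}$ boxes in $\mathcal D_k$, and $\tau_B\le2^{k+1}$ for each. The expected maximum of the third term is therefore at most
$$4n^2E\Big[|\xi|\sum_k2^{-k}\mathbf 1(2^k|\xi|>c)\Big]\le8n^2E\big[|\xi|\min\{|\xi|/c,1\}\big]=8n^2\Big\{\frac{\sigma^2(c)}c+\mathcal B(c)\Big\}.$$

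The term $\sigma(c)nN^{3/4}$ from Step 2 is the geometric mean of the first two terms in (2), so (2) follows. If $0<\sigma<\infty$, take $c=\sigma nN^{1/12}$ and use $\mathcal B(c)\le\sigma^2/c$. The case $\sigma=0$ is trivial. QED.

**Proof of Theorem 3.3.**

**Claim (a).** Write $L_n(\xi)$ and $H_\xi$ to show the increments.

**Step 1 (reduction to bounded increments).** Let $\xi'$ be $\xi\mathbf 1(|\xi|\le b)$ minus its mean, and let $\zeta=\xi-\xi'$. For any fixed path $\gamma_0$,
$$|L_n(\xi)-L_n(\xi')|\le\max_\gamma|H_\zeta(\gamma)|\le L_n(\zeta)+L_n(-\zeta)+|H_\zeta(\gamma_0)|.$$
By Theorem 3.2 and (1), the right side has mean at most $K\operatorname{Var}(\zeta)^{1/2}nN^{3/4}$. As $b\to\infty$, we have $\operatorname{Var}\zeta\to0$ and $\operatorname{Var}\xi'\to\sigma^2$. After rescaling, it suffices to treat the case $|\xi|\le b$ and $\sigma=1$.

In that case, resampling $\xi_B$ lowers $L_n$ by at most $2b\tau_B(\gamma^*)$, where $\gamma^*$ is a maximizing path. Efron–Stein and (1) give $\operatorname{Var}L_n\le Kb^2n^2$. It remains to prove
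$$E[L_n]-\mu_n=o(nN^{3/4}). \tag{B.2}$$

**Step 2 (coarsening).** Fix $\varepsilon>0$. For large $N$, choose an integer $p\ge0$ with $\varepsilon N^{1/6}/2<2^p\le\varepsilon N^{1/6}$. Put $m(k)=\min\{k+p,N\}$ and
$$\tilde H(\gamma)=\sum_k\sum_{B\in\mathcal D_k}\xi_B\tau_B^{(m(k))}.$$
Then
$$H-\tilde H=\sum_{m<N}\ \sum_{k>m-p}\ \sum_{B\in\mathcal D_k}\xi_B\big(\tau_B^{(m)}-\tau_B^{(m+1)}\big).$$
By Lemma A.2.b, the squared coefficients in the $m$th term sum to at most $Kn2^{m+p}x_m$. Use Hoeffding's inequality and Lemma A.3 for both signs, with $\alpha_m=Kbn2^{p/2}x_m$. This gives
$$|E[\max H]-E[\max\tilde H]|\le Kb\,\varepsilon^{1/2}nN^{3/4}. \tag{B.3}$$
Since $b\ge1$, the same bound holds for standard normal increments.

**Step 3 (smoothing).** Put $\beta_m=N^{-1/6}2^{p-m}$. For $C\in\mathcal P_m$, let $U_C$ be the part of $\tilde H$ that comes from the layers with $m(k)=m$. It is constant on $C$. Set $F_C=U_C$ at level $0$. For $C\in\mathcal P_{m+1}$, set
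$$F_C=U_C+\frac1{\beta_m}\log\sum_{C'\in\mathcal P_m,\ C'\subset C}\exp\{\beta_mF_{C'}-\kappa_m(C')\}.$$
Let $F$ be the value at level $N$.

Lemma A.2.a gives $F\le\max\tilde H$. Keeping one term in each sum gives $F\ge\tilde H(\gamma)-\sum_m\kappa_m(\gamma)/\beta_m$ for every $\gamma$. Hence
$$0\le\max\tilde H-F\le KnN^{2/3}/\varepsilon. \tag{B.4}$$

Fix $B\in\mathcal D_k$, put $a=2^{k+1}$, and let primes denote derivatives in $\xi_B$. At level $m(k)$, the functions $F_C$ are affine in $\xi_B$, with slope in $[0,a]$.

Suppose that the functions $G$ at some level $m\ge m(k)$ satisfy
$$0\le G'\le a,\qquad0\le G''\le AaG',\qquad|G'''|\le3A^2a^2G'. \tag{B.5}$$
Let $\langle\cdot\rangle$, Var and Cov refer to the normalized exponential weights in the recursion. A function $Q$ at the next level has $Q'=\langle G'\rangle$ and
$$Q''=\langle G''\rangle+\beta_m\operatorname{Var}(G'),$$
$$Q'''=\langle G'''\rangle+3\beta_m\operatorname{Cov}(G',G'')+\beta_m^2\langle(G'-Q')^3\rangle.$$
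The variance is at most $aQ'$. The covariance is at most $Aa^2Q'$ in absolute value, and the third moment at most $a^2Q'$. Thus $Q$ satisfies (B.5) with $A+\beta_m$ in place of $A$.

Starting from $A=0$, and using $a\sum_{m(k)\le m<N}\beta_m\le4N^{-1/6}$, we obtain
$$\partial_BF\ge0,\qquad 0\le\partial_B^2F\le4\,\partial_BF,\qquad|\partial_B^3F|\le48N^{-1/3}\partial_BF. \tag{B.6}$$
Moreover $\sum_{B\in\mathcal D_k}\partial_BF=2n-1$, since this sum is a weighted average of the numbers of vertices in paths.

**Step 4 (interpolation).** Let the $g_B$ be iid standard normal and independent of the $\xi_B$. Put $\phi(t)=E[F(\sqrt t\,\xi+\sqrt{1-t}\,g)]$. For $0<t<1$, Gaussian integration by parts gives
$$\phi'(t)=\frac1{2\sqrt t}\sum_BE\big[\xi_B\chi_B(\xi_B)-\chi_B'(\xi_B)\big],$$
where $\chi_B(y)$ is $\partial_BF$ at the interpolated point with $\xi_B$ replaced by $y$.

Condition on all variables other than $\xi_B$, and expand at $y=0$. Since $E[\xi]=0$ and $E[\xi^2]=1$, the conditional expectation of the bracket is at most $2b\sup_{|y|\le b}|\chi_B''(y)|$ in absolute value. By (B.6),
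$$|\chi_B''|\le48tN^{-1/3}\chi_B,\qquad\sup_{|y|\le b}\chi_B(y)\le e^{8b}\chi_B(\xi_B).$$
Therefore
$$|\phi'(t)|\le Kbe^{8b}N^{-1/3}\sum_BE[\partial_BF]\le Kbe^{8b}nN^{2/3}.$$

Integrate over $t$, and combine with (B.3) and (B.4) for both increment laws. This yields
$$\limsup_{n\to\infty}\frac{|E[L_n]-\mu_n|}{nN^{3/4}}\le Kb\,\varepsilon^{1/2}.$$
Letting $\varepsilon\to0$ proves (B.2).

**Claim (b).** Define $\xi'=\xi$ on $\{|\xi|\le b\}$, and $\xi'=E[\xi\mid|\xi|>b]$ otherwise. This variable is bounded and centered, has variance at least $\sigma^2(b)$, and is a conditional expectation of $\xi$.

By Jensen's inequality, $e(q)$ is at least the corresponding quantity for $\xi'$. The central limit theorem then gives
$$\liminf_{q\to\infty}e(q)/\sqrt q\ge\sigma(b)/\sqrt{2\pi}.$$
Since $\sigma(b)\to\infty$, we have $e(q)/\sqrt q\to\infty$. Lemma A.4 completes the proof. QED.
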